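\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathbb V}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathscr P}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfF}{\mathsf F}
\newcommand{\rmI}{\mathrm I}
\newcommand{\BE}{\mathsf{BE}}
\newcommand{\CD}{\mathsf{CD}}
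\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\EVI}{\mathsf{EVI}}
\newcommand{\ddtr}{\frac{\mathrm d^+}{\mathrm dt}}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Curvature-dimension conditions in extended spaces]
{Transport distances and the equivalence of the
Bakry-\'Emery, EVI and RCD conditions in extended spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ambrosio, Erbar and Savar\'e proved that the Bakry-\'Emery condition
$\BE(K,\infty)$ for a Dirichlet form implies the evolution variational
inequality (EVI) for its heat flow, relative to two dynamic transport
distances. We show that under this condition the two distances coincide and are
a static Wasserstein distance. We then prove, for every $N\in[1,\infty]$, that
$\BE(K,N)$ is equivalent to $\EVI(K,N)$, and that it holds exactly when the form
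is isomorphic to the Cheeger energy of an extended $\RCD(K,N)$ space. We also
prove that in every extended $\RCD$ space the heat flow satisfies the EVI for
the given Wasserstein distance. An example shows that contractivity of the heat
flow is strictly weaker than these conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a complete separable metric measure space, a Riemannian lower bound on the
Ricci curvature has three equivalent descriptions: the Bakry-\'Emery gradient
estimate $\BE(K,N)$, together with the Sobolev-to-Lipschitz property; the
evolution variational inequality $\EVI(K,N)$ for the heat flow; and the
condition $\RCD(K,N)$, that is, convexity of the entropy along Wasserstein
geodesics together with a quadratic Cheeger energy
\cite{AGS14,AGMR,AGS15,EKS}. Many infinite-dimensional diffusions fall outside
this theory, because their natural distance is infinite for almost every pair of
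points and does not generate the topology.

Ambrosio, Erbar and Savar\'e \cite{AES} built a framework for such examples.
They associate to a Dirichlet form $\cE$ a distance $W_\cE$ of Benamou-Brenier
type and a dual distance $W_{\cE,*}$. If $\cE$ is the Cheeger energy of an
extended distance $\sfd$, with Wasserstein distance $W_\sfd$, then
$W_\sfd\le W_{\cE,*}\le W_\cE$. Their main theorem is the implication
\begin{equation}\label{eq:old}
\BE(K,\infty)\quad\Longrightarrow\quad
\EVI(K,\infty)\ \text{ relative to $W_{\cE,*}$ and to $W_\cE$}.
\end{equation}
The EVI for the static distance $W_\sfd$ is known on several classes of
configuration spaces \cite{EH,DSS,Su} and on inverse limits of ordinary $\RCD$
spaces \cite{SY}. Suzuki and Yokota \cite[Sect.~1]{SY} record two open problems:
whether $\RCD$ implies the EVI in a general extended space, and whether
$W_\cE=W_\sfd$ on the Wiener space.

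Our aim is to replace \eqref{eq:old} by an equivalence. For all $K\in\R$ and
$N\in[1,\infty]$, with no topological or separability assumption,
Theorem~\ref{thm:main1} gives
\[
\BE(K,N)\iff\EVI(K,N)\iff
\begin{array}{c}
\text{$\cE$ is isomorphic to the Cheeger energy}\\
\text{of an extended $\RCD(K,N)$ space.}
\end{array}
\]
Theorem~\ref{thm:main2} shows that in \emph{every} extended $\RCD(K,N)$ space
\[
W_\sfd=W_{\cE,*}=W_\cE
\]
on absolutely continuous measures, and that $\EVI(K,N)$ holds for $W_\sfd$.
Both problems above thus have an affirmative answer. As in \cite{AES}, the
reference measure is a probability and the heat flow acts on absolutely
continuous measures.

The paper is organized as follows. Section~\ref{sec:pre} fixes the definitions
and states the results we borrow. In Section~\ref{sec:model} we realize a form
satisfying $\BE(K,\infty)$ on the Gelfand spectrum of its algebra of functions
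with bounded gradient. Compactifications of this kind go back to Fukushima
\cite{Fu}; see \cite{Sa} for extended spaces. Wasserstein geodesics exist there
by compactness. As in \cite{AGS15}, Wang's log-Harnack inequality \cite{Wa}
shows that the heat flow makes them absolutely continuous, and this identifies
the three distances.

Section~\ref{sec:dim} adds the dimension to \eqref{eq:old}, by means of a
space-time contraction estimate of the type found in \cite{Ku,EKS}.
Section~\ref{sec:conv} proves the converse. Deriving a gradient estimate by
linearizing a contraction estimate is a known method, see \cite{BGGK}. The
difficulty here is that the linearization of $W_\cE$ need not be the dual
norm of $\cE$. We show that the EVI forces it to be.

Section~\ref{sec:rcd} treats the passage from $\RCD$ to the EVI. The proofs in
\cite{AGS14,AGMR} compare the derivative of the entropy along geodesics with the
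derivative of $W_\sfd^2$ along the heat flow. They use measures with bounded
support and Kantorovich potentials, and in an extended space there may be none
to use. We keep their scheme with two substitutes. The first is a variant of
Rajala's interpolation with bounded densities \cite{Ra}, in which a
quadratically small mass is discarded. The second is an $L^1$ penalization of
the target measure, which produces bounded potentials.
Section~\ref{sec:main} assembles the main theorems.

Section~\ref{sec:ex} discusses the Wiener space and gives a counterexample. It
is asked in \cite[before Prop.~10.15]{AES} whether contractivity of the heat
flow for $W_{\cE,*}$ implies $\BE(K,\infty)$. It does not, even if the entropy
is geodesically convex. The example also shows that the corresponding assertion
for $W_\cE$, the first half of \cite[Thm.~10.14]{AES}, fails as stated. None of
the results we borrow depends on that assertion.

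\section{Preliminaries}\label{sec:pre}

\subsection{Energy measure spaces and dynamic distances}

An \emph{energy measure space} $(X,\mathcal B,\cE,\m)$ is a probability space
with a strongly local symmetric Dirichlet form
$\cE(f,g)=\int\Gamma(f,g)\dd\m$ admitting a carr\'e du champ \cite{BH}. We write
$\V$, $\Delta$, $\sfP$ for its domain, generator and semigroup, and
\[
\cA:=\{f\in\V: f,\Gamma(f)\in L^\infty\},\qquad
\|f\|_\cA:=\|f\|_\infty+\|\Gamma(f)\|_\infty^{1/2}.
\]
We always assume that $1\in\V$, $\cE(1)=0$, and that $\cA$ is dense in $L^2$.
These conditions are implicit in \cite{AES}: they are needed for $\sfP$ to
preserve mass and for the distances below to separate measures. Two energy
measure spaces are \emph{isomorphic} if an isomorphism of their measure algebras
carries one form to the other.

Let $\cP^a$ be the set of probability measures $\mu=\rho\m$, which we identify
with their densities, and let $\ent(\mu)=\int\rho\log\rho\dd\m$. A curve
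$(\mu_s)_{s\in[0,1]}$ in $\cP^a$ is \emph{admissible with speed}
$c\in L^2(0,1)$ if
\[
\Big|\int f\dd(\mu_t-\mu_s)\Big|\le
\int_s^tc(r)\Big(\int\Gamma(f)\dd\mu_r\Big)^{1/2}\dd r
\qquad\forall f\in\cA,\ s<t.
\]
Then $W_\cE(\mu_0,\mu_1)$ is the infimum of $\|c\|_{L^2}$ over admissible
curves with these endpoints, and
\begin{multline*}
\tfrac12W_{\cE,*}^2(\mu_0,\mu_1):=
\sup\Big\{\int\phi_1\dd\mu_1-\int\phi_0\dd\mu_0:\\
\phi\in C^1([0,1];\cA),\ \partial_s\phi_s+\tfrac12\Gamma(\phi_s)\le0\Big\}.
\end{multline*}
We recall some facts from \cite[Sects.~7.2, 10.1, 10.2]{AES}. Both are extended
distances and $W_{\cE,*}\le W_\cE$. Their squares are jointly convex, and the
same proofs cover countable convex combinations. If $\psi\in C([0,1];\V)$ is
uniformly bounded and $\partial_s\psi+\frac12\vartheta(s)\Gamma(\psi)\le0$, with
$\vartheta$ positive and continuous, then
\begin{equation}\label{eq:timechange}
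\int\psi_1\dd\mu_1-\int\psi_0\dd\mu_0\le
\frac{W_{\cE,*}^2(\mu_0,\mu_1)}{2\int_0^1\vartheta\dd s}.
\end{equation}
With $\sfF(\rho)=4\cE(\sqrt\rho)$, every $\rho\in D(\ent)$ satisfies
\begin{equation}\label{eq:heat}
W_\cE(\sfP_s\rho,\sfP_t\rho)\le\int_s^t\sqrt{\sfF(\sfP_r\rho)}\dd r,\qquad
\int_0^t\sfF(\sfP_r\rho)\dd r=\ent(\rho)-\ent(\sfP_t\rho).
\end{equation}

\subsection{Extended metric measure spaces}

An \emph{extended metric measure space} $(X,\tau,\sfd,\m)$ consists of a
Hausdorff space, a Radon probability measure $\m$, and a distance
$\sfd$ with values in $[0,\infty]$ which is a supremum of continuous
semidistances. The topology is required to be generated by the class $\Lip_b$ of
bounded, continuous, $\sfd$-Lipschitz functions \cite[Defs.~4.1, 4.7]{AES}. On
the set $\cP(X)$ of Radon probability measures, the quadratic Wasserstein
distance $W_\sfd$ is weakly lower semicontinuous and optimal plans exist
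\cite[Sect.~5.1]{AES}. An extended metric space is \emph{geodesic} if points at
finite distance are joined by geodesics.

The Cheeger energy $\Ch$ is the $L^2$ relaxation of the upper integral of
$\Lip_a(f)^2$, where $f\in\Lip_b$ and $\Lip_a$ is the asymptotic Lipschitz
constant. We call the space \emph{Hilbertian} if $(X,\sfd)$ is complete and $\Ch$
is quadratic. In that case \cite[Thm.~12.8, Props.~7.9, 6.3]{AES} give:
\begin{itemize}
\item[(H1)] $\cE=\Ch$ defines an energy measure space, and
$W_\sfd\le W_{\cE,*}$ on $\cP^a$;
\item[(H2)] for $f\in\V$ there are $f_n\in\Lip_b$ and measurable
$G_n\ge\Lip_a(f_n)$ with $f_n\to f$ and $G_n\to\sqrt{\Gamma(f)}$ in $L^2$.
\end{itemize}
In (H2) we have $\limsup_n\cE(f_n)\le\cE(f)$, so $f_n\to f$ in the Hilbert space
$\V$. By truncation we may assume $\|f_n\|_\infty\le\|f\|_\infty$.

\begin{remark}[Reduction to bounded densities]\label{rem:bounded}
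Cut an optimal plan between $\rho_0\m$ and $\rho_1\m$ along the sets
$\{k-1\le\rho_0(x)\vee\rho_1(y)<k\}$. The marginals of each piece have bounded
densities. By countable convexity, the inequalities $W_\cE\le W_\sfd$ and
$W_{\cE,*}\le W_\sfd$ therefore hold on $\cP^a$ as soon as they hold for bounded
densities.
\end{remark}

\subsection{Curvature-dimension conditions}

Let $K\in\R$, $N\in[1,\infty]$, $\kappa=K/N$ and
$\rmI_K(t)=\int_0^t\e^{Ks}\dd s$. Define $\Theta$ and $\Psi$ by
\[
\Theta''+\kappa\Theta=1,\quad\Theta(0)=\Theta'(0)=0,\qquad
\Psi(a)=N(1-\e^{-a/N})\le a.
\]
For $N=\infty$ this means $\Theta(w)=w^2/2$ and $\Psi(a)=a$. The following are
the conditions of \cite{AGS15,EKS}.

\begin{definition}[$\BE$, $\EVI$, $\CD$ and $\RCD$]\label{def:cd}
Let $W$ be an extended distance on $\cP^a$.
\begin{itemize}
\item[(a)] $\BE(K,N)$ holds if, for all $f\in\V$ and $t>0$,
\begin{equation}\label{eq:BE}
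\e^{2Kt}\Gamma(\sfP_tf)+\tfrac2N\rmI_{2K}(t)(\Delta\sfP_tf)^2
\le\sfP_t\Gamma(f)\qquad\m\text{-a.e.}
\end{equation}
\item[(b)] $\EVI(K,N)$ holds for $W$ if, whenever $\mu\in\cP^a$,
$\sigma\in D(\ent)$ and $W(\mu,\sigma)<\infty$, the quantities
$\ent(\sfP_t\mu)$ and $w_t=W(\sfP_t\mu,\sigma)$ are finite for $t>0$ and
\begin{equation}\label{eq:EVI}
\ddtr\Theta(w_t)+K\Theta(w_t)\le\Psi\big(\ent(\sigma)-\ent(\sfP_t\mu)\big)
\end{equation}
at every $t\ge0$ with $\sfP_t\mu\in D(\ent)$. Here $\mathrm d^+/\mathrm dt$ is
the upper right derivative.
\item[(c)] $\CD(K,N)$ holds for $W$ if any $\mu,\sigma\in D(\ent)$ with
$w=W(\mu,\sigma)\in(0,\infty)$ are joined by a unit speed geodesic
$(\nu_s)_{s\in[0,w]}$ with $\ent(\nu_s)\le\bar E(s)$, for some
$\bar E\in C^2([0,w])$ solving
\[
\bar E''=K+\tfrac1N(\bar E')^2,\qquad
\bar E(0)=\ent(\mu),\quad\bar E(w)=\ent(\sigma).
\]
\end{itemize}
An \emph{extended $\RCD(K,N)$ space} is a Hilbertian extended metric measure
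space in which $\CD(K,N)$ holds for $W_\sfd$.
\end{definition}

Since $\bar E''\ge K$, $\CD(K,N)$ implies $\CD(K,\infty)$. For $N<\infty$ the
function $v=\e^{-\bar E/N}$ is a positive solution of $v''+\kappa v=0$, so (c)
is the entropic condition of \cite{EKS}. Positivity forces $\kappa w^2<\pi^2$,
and $v(w)=v(0)(1-\kappa\Theta(w))+v'(0)\Theta'(w)$. Hence
\begin{equation}\label{eq:ode}
\Theta'(w)>0,\qquad
\Theta'(w)\bar E'(0)+K\Theta(w)=\Psi\big(\bar E(w)-\bar E(0)\big),
\end{equation}
and this is also true for $N=\infty$.

In the next statement, (a) is \cite[Cor.~2.3]{AGS15}, and (b), (c) are
\cite[Thm.~11.1, Cor.~11.3, Thm.~11.4]{AES}.

\begin{theorem}[Known consequences of $\BE(K,\infty)$]\label{thm:known}
If $\BE(K,\infty)$ holds, then:
\begin{itemize}
\item[(a)] $\sfP_tL^\infty\subset\cA$ for $t>0$; in particular $\cA$ is dense in
$\V$;
\item[(b)] $\EVI(K,\infty)$ holds for $W_{\cE,*}$ and for $W_\cE$;
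\item[(c)] $(D(\ent),W_\cE)$ is geodesic, and $\ent$ is $K$-convex along all its
geodesics.
\end{itemize}
\end{theorem}

\subsection{Weighted dual norms}

Let $\cR$ be the set of $\rho\in\cP^a$ with $\log\rho\in L^\infty$. It is
invariant under $\sfP$. For $\rho\in\cR$ put
$\cE_\rho(f,g)=\int\Gamma(f,g)\rho\dd\m$, with $\cE_\rho(f)=\infty$ if
$f\notin\V$, and
\[
\|\xi\|_\rho^2:=\sup_{f\in\V}\Big(2\int f\xi\dd\m-\cE_\rho(f)\Big),
\qquad\xi\in L^\infty.
\]
If $\|\xi\|_\rho<\infty$ then $\int\xi\dd\m=0$, so $\rho+\eps\xi\in\cR$ for
small $\eps$.

\begin{lemma}\label{lem:dual}
For $\rho\in\cR$ and $f\in L^\infty$,
\begin{equation}\label{eq:dual}
\cE_\rho(f)=\sup_{\xi\in L^\infty}\Big(2\int f\xi\dd\m-\|\xi\|_\rho^2\Big).
\end{equation}
For $\xi\in L^\infty$ with $\|\xi\|_\rho<\infty$,
\begin{equation}\label{eq:upper}
W_\cE(\rho,\rho+\eps\xi)\le\eps\|\xi\|_\rho+o(\eps)\qquad
\text{as }\eps\downarrow0.
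\end{equation}
\end{lemma}
\begin{proof}
The inequality $\ge$ in \eqref{eq:dual} is clear. The form $\cE_\rho$ is a
Dirichlet form on $L^2(\m)$; let $\Delta_\rho$ be its generator. The functions
$f_n=n(n-\Delta_\rho)^{-1}f$ and $\xi_n=n(f-f_n)=-\Delta_\rho f_n$ are bounded,
and $\|\xi_n\|^2_\rho=\cE_\rho(f_n)\le\int f\xi_n\dd\m$. So the supremum is at
least $\liminf_n\cE_\rho(f_n)\ge\cE_\rho(f)$. For \eqref{eq:upper}, the segment
$\rho+s\eps\xi$ is admissible with constant speed
$\eps\|\xi\|_\rho(1-\eps\|\xi/\rho\|_\infty)^{-1/2}$.
\end{proof}

\section{A compact model and identification of the distances}\label{sec:model}

In this section the energy measure space satisfies $\BE(K,\infty)$. Let
$\mathcal F$ be the set of finite families $F=(f_1,\dots,f_n)$ in $\cA$ with
$\Gamma(f_j)\le1$. Let $W_{\max}$ be the quadratic Wasserstein distance on
$\R^n$ with the maximum norm.

\begin{theorem}[Static representation]\label{thm:model}
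The form $\cE$ is isomorphic to the Cheeger energy of an extended metric measure
space which is $\tau$-compact, complete and geodesic, and in which
$W_\sfd=W_{\cE,*}=W_\cE$ on $\cP^a$. Moreover
\begin{equation}\label{eq:proj}
W_\cE(\mu,\nu)=W_{\cE,*}(\mu,\nu)
=\sup_{F\in\mathcal F}W_{\max}(F_\sharp\mu,F_\sharp\nu)
\qquad\forall\mu,\nu\in\cP^a.
\end{equation}
\end{theorem}

We first construct the space. By Gelfand's theorem the closure of $\cA$ in
$L^\infty$ is isomorphic, as an algebra and a lattice, to $C(\hat X)$ for a
compact Hausdorff space $\hat X$. Integration against $\m$ defines a Radon
probability measure $\hat\m$ with full support. Since $\cA$ is dense in $L^2$,
the isomorphism extends to a unitary lattice isomorphism
$L^2(\m)\to L^2(\hat\m)$ fixing $1$. This map preserves indicator functions, so
it comes from an isomorphism of the measure algebras. We use it to transfer
$\cE$, and drop the hats.

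Thus $X$ is compact and $\cA$ is a dense subalgebra of $C(X)$. We always use
continuous representatives. Set
\[
\sfd_F(x,y):=\max_j|f_j(x)-f_j(y)|,\qquad\sfd:=\sup_{F\in\mathcal F}\sfd_F.
\]
By locality, $\sfd_F(x,\cdot)\in\cA$ and $\Gamma(\sfd_F(x,\cdot))\le1$.

This is an instance of the construction in \cite[Sect.~12.1]{AES}. By
\cite[Prop.~12.2, Thm.~12.5]{AES}, it gives an extended metric measure space
with $W_\sfd\le W_{\cE,*}$, and $\Ch=\cE$ provided $\cE$ is \emph{upper
regular}. This means that each $f\in\V$ is an $L^2$ limit of functions
$f_n\in\Lip_b$ with $\Gamma(f_n)\le g_n^2$, where $g_n\geq0$ is bounded and upper
semicontinuous and $\limsup_n\int g_n^2\dd\m\le\cE(f)$. To check it, take
$h_n\in\cA$ converging to $f$ in $\V$, and put $f_n=\sfP_{1/n}h_n$ and
$g_n^2=\e^{-2K/n}\sfP_{1/n}\Gamma(h_n)\in C(X)$. So $\Ch=\cE$.

\begin{lemma}[Geodesics]\label{lem:geo}
The spaces $(X,\sfd)$ and $(\cP(X),W_\sfd)$ are complete and geodesic.
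\end{lemma}
\begin{proof}
A lower semicontinuous distance on a compact space is complete, so it suffices
to find midpoints. For $X$ we adapt the usual argument for intrinsic distances,
see \cite{Sto}. Let $\sfd(x,y)=2r<\infty$ and suppose that the closed balls of
radius $r$ about $x$ and $y$ are disjoint. By compactness there are
$F\in\mathcal F$ and $r'>r$ such that $\{\sfd_F(x,\cdot)\le r'\}$ and
$\{\sfd_F(y,\cdot)\le r'\}$ are disjoint. Then
$f=(r'-\sfd_F(x,\cdot))^+-(r'-\sfd_F(y,\cdot))^+$ satisfies $\Gamma(f)\le1$ and
$f(x)-f(y)=2r'>\sfd(x,y)$, a contradiction.

Let $\pi$ be an optimal plan of finite cost between $\mu,\nu\in\cP(X)$. Given a
finite Borel partition of $X\times X$, choose in each cell $Q$ of positive
measure a point $(x_Q,y_Q)$ at which $\sfd^2$ does not exceed its $\pi$-average
on $Q$. Let $z_Q$ be a midpoint of $x_Q$ and $y_Q$. Along the net of partitions,
$\sum\pi(Q)\delta_{x_Q}\to\mu$ and $\sum\pi(Q)\delta_{y_Q}\to\nu$ weakly. By
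lower semicontinuity, any weak cluster point of $\sum\pi(Q)\delta_{z_Q}$ is a
midpoint of $\mu$ and $\nu$.
\end{proof}

\begin{lemma}[Pointwise gradient bounds]\label{lem:slope}
Let $f\in\cA$ and $0\le g\in C(X)$ satisfy $\Gamma(f)\le g^2$. Then the slope of
$f$ is at most $g$ everywhere. If $(\mu_s)$ is a $W_\sfd$-geodesic in $\cP(X)$
with speed $w$, then $s\mapsto\int f\dd\mu_s$ is Lipschitz and
\[
\Big|\frac{\mathrm d}{\mathrm ds}\int f\dd\mu_s\Big|
\le w\|g\|_{L^2(\mu_s)}\qquad\text{for a.e.\ }s.
\]
\end{lemma}
\begin{proof}
The first part is the localization argument of \cite[Thm.~12.5]{AES}. Fix $x$
and $c>g(x)$. By compactness there are $u=\sfd_F(x,\cdot)$ and $r>0$ with
$\{u\le r\}\subset\{g<c\}$. The function $h=u\vee(r\wedge c^{-1}|f-f(x)|)$ equals
$u$ on $\{u\ge r\}$, so $\Gamma(h)\le1$ by locality. Hence
$h(y)\le\sfd(x,y)$, which gives $|f(y)-f(x)|\le c\,\sfd(x,y)$ when
$\sfd(x,y)<r$.

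Now integrate the slope along a geodesic from $x$ to $y$, and approximate $g$
uniformly by elements of $\cA$. For every $\eta>0$ we find $C$ such that
\[
|f(y)-f(x)|\le(g(x)+\eta)\sfd(x,y)+C\sfd^2(x,y)\qquad\forall x,y\in X.
\]
Integrate this against an optimal plan between $\mu_s$ and $\mu_{s'}$, let
$s'\to s$, and then let $\eta\downarrow0$.
\end{proof}

\begin{lemma}[Log-Harnack inequality]\label{lem:LH}
For $t>0$ there is $C_t<\infty$ such that
\[
\sfP_th(y)\le\log\sfP_t\e^h(x)+C_t\sfd^2(x,y)
\qquad\forall h\in L^\infty,\ x,y\in X.
\]
\end{lemma}
\begin{proof}
Let $c=2t\e^{-2|K|t}$ and $\psi_s=c\,\sfP_{ts}\log\sfP_{t(1-s)}\e^h$. This curve
is uniformly bounded, continuous in $\V$ on $[0,1]$, and
$\psi_0,\psi_1\in\cA$. The chain rule and \eqref{eq:BE} give
\[
\partial_s\psi_s=-ct\,\sfP_{ts}\Gamma(\log\sfP_{t(1-s)}\e^h)
\le-\tfrac12\Gamma(\psi_s).
\]
Extend $\psi$ by $\psi_0-Cs$ for $s<0$ and by $\psi_1-C(s-1)$ for $s>1$. For
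large $C$ it remains a subsolution. Convolve in time with an even mollifier
supported in $[-\eps,\eps]$. The result $\phi$ belongs to $C^1(\R;L^\infty)$,
and
\[
\Gamma(\phi_s)\le-2\partial_s\phi_s,\qquad
\phi_{-\eps}=\psi_0+C\eps,\qquad\phi_{1+\eps}=\psi_1-C\eps.
\]
Thus the $\phi_s$ lie in $\cA$ and are uniformly Lipschitz, and
$\phi\in C^1(\R;C(X))$. If $\sfd(x,y)<\infty$, let $\gamma:[-\eps,1+\eps]\to X$
be a geodesic from $x$ to $y$. By Lemma~\ref{lem:slope}, with
$g_s^2=-2\partial_s\phi_s$, the derivative of $\phi_s(\gamma_s)$ is a.e.\ at most
$g_s(\gamma_s)|\dot\gamma|-\frac12g_s^2(\gamma_s)\le\frac12|\dot\gamma|^2$.
Integrating and letting $\eps\downarrow0$ gives
$\psi_1(y)-\psi_0(x)\le\frac12\sfd^2(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We show that $W_\cE\le W_\sfd$. By Remark~\ref{rem:bounded} it is enough to
consider $\mu_0,\mu_1$ with bounded densities and
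$w=W_\sfd(\mu_0,\mu_1)<\infty$. Join them by a geodesic
$(\mu_s)_{s\in[0,1]}$ in $\cP(X)$, which may consist of singular measures. Fix
$t>0$ and define positive functionals on $L^\infty$ by
$\nu_s(h)=\int\sfP_th\dd\mu_s$. Lemma~\ref{lem:LH} with $h=n1_B$, integrated
against an optimal plan between $\mu_0$ and $\mu_s$, gives
\[
n\,\nu_s(1_B)\le\log\big(1+\e^n\,(\sfP_t\mu_0)(B)\big)+C_tw^2.
\]
Since $n$ is arbitrary, $\nu_s(1_B)\to0$ as $\m(B)\to0$. So $\nu_s$ is
represented, on all of $L^\infty$, by an element of $\cP^a$.

For $f\in\cA$, apply Lemma~\ref{lem:slope} to $\sfP_tf$ and
$g^2=\e^{-2Kt}\sfP_t\Gamma(f)$. It gives
\[
\Big|\frac{\mathrm d}{\mathrm ds}\int f\dd\nu_s\Big|
\le\e^{-Kt}w\Big(\int\Gamma(f)\dd\nu_s\Big)^{1/2}.
\]
Hence $W_\cE(\sfP_t\mu_0,\sfP_t\mu_1)\le\e^{-Kt}w$. By \eqref{eq:heat},
$W_\cE^2(\mu_i,\sfP_t\mu_i)\le t\ent(\mu_i)$. Letting $t\downarrow0$ we obtain
$W_\cE(\mu_0,\mu_1)\le w$.

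Finally, $W_\sfd=\sup_FW_{\sfd_F}$ and
$W_{\sfd_F}(\mu,\nu)=W_{\max}(F_\sharp\mu,F_\sharp\nu)$, by
\cite[Thm.~5.1(c) and proof of Prop.~5.3]{AES}. This proves \eqref{eq:proj},
whose terms are invariant under isomorphism.
\end{proof}

\section{From gradient estimates to the dimensional EVI}\label{sec:dim}

Suppose that $\EVI(K,\infty)$ holds for $W$. Let $(\nu_s)_{s\in[0,w]}$ be a unit
speed geodesic in $D(\ent)$ and put $E(s)=\ent(\nu_s)$. The triangle inequality
through $\nu_{p+h}$, and \eqref{eq:EVI} with $\sigma=\nu_{p+h}$, give
\begin{equation}\label{eq:firstvar}
\ddtr W(\sfP_t\nu_p,\nu_w)\Big|_{t=0}\le
\liminf_{h\downarrow0}\frac{E(p+h)-E(p)}h,\qquad0\le p<w.
\end{equation}

\begin{lemma}\label{lem:upgrade}
If $\EVI(K,\infty)$ and $\CD(K,N)$ hold for $W$, then so does $\EVI(K,N)$.
\end{lemma}
\begin{proof}
By the semigroup property it suffices to prove \eqref{eq:EVI} at $t=0$ for
$\mu\in D(\ent)$. If $\mu=\sigma$, then $\EVI(K,\infty)$ gives $w_t^2=o(t)$,
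which is enough. Otherwise apply \eqref{eq:firstvar}, with $p=0$, to the
geodesic of Definition~\ref{def:cd}(c). The right side is at most $\bar E'(0)$,
and \eqref{eq:ode} gives the claim.
\end{proof}

\begin{theorem}[Dimensional convexity and EVI]\label{thm:dim}
If $\BE(K,N)$ holds, then $\CD(K,N)$ and $\EVI(K,N)$ hold for
$W=W_\cE=W_{\cE,*}$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:known} and Lemma~\ref{lem:upgrade} we need only prove
$\CD(K,N)$, for $N<\infty$.

\textbf{Step 1: contraction at unequal times.} Let $a,b,\eps>0$ and
$\theta(r)=\eps(a+(b-a)r)$. For $\phi$ as in the definition of $W_{\cE,*}$, put
$\psi_r=\sfP_{\theta(r)}\phi_r$. By \eqref{eq:BE},
\[
\partial_r\psi+\tfrac12\e^{2K\theta}\Gamma(\psi)
\le\theta'\Delta\psi-\tfrac1N\rmI_{2K}(\theta)(\Delta\psi)^2
\le\frac{N(\theta')^2}{4\rmI_{2K}(\theta)}.
\]
Subtract from $\psi$ a primitive of the right side, use \eqref{eq:timechange},
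and take the supremum over $\phi$. If $\delta=W(\mu,\nu)<\infty$, we obtain
\begin{equation}\label{eq:spacetime}
\begin{aligned}
\tfrac12W^2(\sfP_{a\eps}\mu,\sfP_{b\eps}\nu)
&\le\frac{\delta^2}{2\int_0^1\e^{2K\theta}\dd r}
+\frac N4\int_0^1\frac{(\theta')^2}{\rmI_{2K}(\theta)}\dd r\\
&=\frac{\delta^2}2+\eps\Big(\frac N4(b-a)\log\frac ba
-\frac K2(a+b)\delta^2\Big)+o(\eps).
\end{aligned}
\end{equation}

\textbf{Step 2: the differential inequality.} Let $(\nu_s)_{s\in[0,w]}$ be a
unit speed geodesic in $D(\ent)$. The function $E$ is $K$-convex by
Theorem~\ref{thm:known}(c). It is lower semicontinuous, because $\nu_s$ is
weakly continuous in the compact model. Hence $E$ is continuous on $[0,w]$. Let
$p<q$ be interior points at which $E$ is differentiable. The inequality
\[
w\le W(\nu_0,\sfP_{a\eps}\nu_p)+W(\sfP_{a\eps}\nu_p,\sfP_{b\eps}\nu_q)
+W(\sfP_{b\eps}\nu_q,\nu_w)
\]
is an equality at $\eps=0$. Estimate the outer terms by \eqref{eq:firstvar},
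applied to the geodesic and to its reversal, and the middle term by
\eqref{eq:spacetime}. This gives
\[
0\le bE'(q)-aE'(p)+\frac{N(b-a)\log(b/a)}{4(q-p)}-\frac K2(a+b)(q-p).
\]
Take $a=1$ and $b=1+\lambda(q-p)$, divide by $q-p$, and let $q\downarrow p$. For
a.e.\ $p$ and all $\lambda\in\R$ we get
$E''(p)+\lambda E'(p)+N\lambda^2/4\ge K$. Hence $E''\ge K+(E')^2/N$ a.e.

The singular part of $E''$ is nonnegative, so $u=\e^{-E/N}$ satisfies
$u''+\kappa u\le0$ in distributions. Since $u$ is positive and continuous on
$[0,w]$, Sturm comparison gives $\kappa w^2<\pi^2$ and $u\ge v>0$, where $v$
solves $v''+\kappa v=0$ with the same boundary values. Take $\bar E=-N\log v$.
\end{proof}

\section{From the EVI to gradient estimates}\label{sec:conv}

The converse needs very little from the distance, and only regular densities.

\begin{theorem}[The EVI implies $\BE$]\label{thm:conv}
In an energy measure space, let $W\le W_\cE$ be an extended distance on $\cP^a$
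with $W^2$ jointly convex. Suppose that \eqref{eq:EVI} holds for all $t\ge0$ and
all $\mu,\sigma\in\cR$ at finite distance. Then $\BE(K,N)$ holds.
\end{theorem}

We need a lower bound for $W$ that matches \eqref{eq:upper}. The EVI supplies
such a bound for a test function $f$, but only at the density proportional to
$\e^{-f}$. Joint convexity transfers it to every other density in $\cR$.

\begin{lemma}[Infinitesimal lower bound]\label{lem:lower}
Under the assumptions of Theorem~\ref{thm:conv}, let $\rho,\rho_\eps\in\cR$
satisfy $(\rho_\eps-\rho)/\eps\to\xi$ in $L^2$ and
$\limsup_{\eps\downarrow0}W(\rho,\rho_\eps)/\eps\le L<\infty$. Then
\[
2\int f\xi\dd\m\le\cE_\rho(f)+L^2\qquad\forall f\in\V\cap L^\infty.
\]
\end{lemma}
\begin{proof}
Let $r=\e^{-f}/\int\e^{-f}\dd\m\in\cR\cap\V$. Then
$\sfF(\sfP_tr)\to\sfF(r)=\cE_r(f)$ as $t\downarrow0$. By \eqref{eq:heat},
$W(r,\sfP_tr)\le t\,\cE_r(f)^{1/2}+o(t)$. Thus \eqref{eq:EVI} at $t=0$ and
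$\Psi(a)\le a$ give, for $r'\in\cR$ with $w=W(r,r')$ small,
\begin{equation}\label{eq:HWI}
\ent(r)-\ent(r')\le w\,\cE_r(f)^{1/2}+O(w^2).
\end{equation}
Write $r=\vartheta\rho+(1-\vartheta)\rho'$, with $\vartheta\in(0,1)$ small and
$\rho'\in\cR$. For $\xi'\in L^\infty$ with $\|\xi'\|_{\rho'}<\infty$, put
$r_\eps=\vartheta\rho_\eps+(1-\vartheta)(\rho'+\eps\xi')$. Joint convexity and
\eqref{eq:upper} give
\[
\limsup_{\eps\downarrow0}\eps^{-2}W^2(r,r_\eps)
\le\vartheta L^2+(1-\vartheta)\|\xi'\|^2_{\rho'}.
\]
Moreover $\ent(r)-\ent(r_\eps)=\int f(r_\eps-r)\dd\m+O(\|r_\eps-r\|_2^2)$.
By \eqref{eq:HWI}, Young's inequality and
$\cE_r=\vartheta\cE_\rho+(1-\vartheta)\cE_{\rho'}$,
\[
\vartheta\Big(2\int f\xi\dd\m-L^2-\cE_\rho(f)\Big)
+(1-\vartheta)\Big(2\int f\xi'\dd\m-\|\xi'\|^2_{\rho'}-\cE_{\rho'}(f)\Big)\le0.
\]
By \eqref{eq:dual}, the supremum of the second bracket over $\xi'$ is zero.
\end{proof}

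\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Fix $\rho\in\cR$, $\xi\in L^\infty$ with $\|\xi\|_\rho<\infty$, and
$\lambda\in\R$. If $N=\infty$, take $\lambda=0$ and omit the terms containing
$N$ below. For small $\eps>0$ put $b=1+\lambda\eps$ and
\[
\omega(s)=W\big(\sfP_s\rho,\sfP_{bs}(\rho+\eps\xi)\big),\qquad
D(s)=\ent(\sfP_{bs}(\rho+\eps\xi))-\ent(\sfP_s\rho).
\]
By \eqref{eq:heat} both flows are absolutely continuous for $W$, and their
entropies are continuous. So \eqref{eq:EVI} can be integrated, and it bounds
left derivatives as well. We add the inequalities for the two flows, using the
rule for differentiating along the diagonal \cite[Lem.~4.3.4]{AGS08}. For
a.e.\ $s$,
\[
\frac{\mathrm d}{\mathrm ds}\Theta(\omega)+(1+b)K\Theta(\omega)
\le\Psi(D)+b\Psi(-D)\le N(1-\sqrt b)^2.
\]
By \eqref{eq:upper}, it follows that $\Theta(\omega)=O(\eps^2)$ uniformly on
$[0,t]$. Since $\omega$ is continuous and $\omega(0)=O(\eps)$, we have
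$\omega=O(\eps)$ there, and
\[
\e^{2Kt}\limsup_{\eps\downarrow0}\frac{\omega(t)^2}{\eps^2}
\le\|\xi\|_\rho^2+\frac N2\lambda^2\rmI_{2K}(t).
\]
The derivative of $\sfP_{bt}(\rho+\eps\xi)$ at $\eps=0$ is
$\sfP_t\xi+\lambda t\Delta\sfP_t\rho$. For $f\in\V\cap L^\infty$,
Lemma~\ref{lem:lower} at the density $\sfP_t\rho$ therefore gives
\begin{multline*}
2\int\xi\,\sfP_tf\dd\m+2\lambda t\int\rho\,\Delta\sfP_tf\dd\m\\
\le\int\rho\,\sfP_t\Gamma(f)\dd\m
+\e^{-2Kt}\Big(\|\xi\|_\rho^2+\frac N2\lambda^2\rmI_{2K}(t)\Big).
\end{multline*}
Optimize over $\xi$ by \eqref{eq:dual}. The resulting inequality is linear in
$\rho\in\cR$, so it holds pointwise:
\[
\e^{2Kt}\Gamma(\sfP_tf)+2\lambda t\Delta\sfP_tf
-\tfrac N2\lambda^2\rmI_{-2K}(t)\le\sfP_t\Gamma(f)\qquad\m\text{-a.e.}
\]
The supremum over rational $\lambda$ gives \eqref{eq:BE} with
$c(t)=t^2/\rmI_{-2K}(t)$ in place of $\rmI_{2K}(t)$.

To recover the stated coefficient, let $h=t/n$. Use the estimate with time $h$
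for the function $\sfP_{jh}f$, apply $\e^{2Kjh}\sfP_{t-(j+1)h}$, and sum over
$0\le j<n$. By Jensen's inequality we obtain \eqref{eq:BE} with coefficient
$c(h)\sum_j\e^{2Kjh}$, which tends to $\rmI_{2K}(t)$. Finally,
$\V\cap L^\infty$ is dense in $\V$.
\end{proof}

\section{From convexity of the entropy to the EVI}\label{sec:rcd}

In this section $(X,\tau,\sfd,\m)$ is an extended $\RCD(K,\infty)$ space,
$\cE=\Ch$ and $W=W_\sfd$. We prove the following.

\begin{theorem}[The EVI for regular densities]\label{thm:rcd}
We have $W=W_{\cE,*}$ on $\cP^a$. Moreover \eqref{eq:EVI} holds, with
$N=\infty$, for all $t\geq0$ and all $\mu,\sigma\in\cR$ at finite distance.
\end{theorem}

\subsection{Interpolation with bounded densities}

We extend $W^2$ to pairs of subprobability measures of equal mass, as the
minimal value of $\int\sfd^2\dd\pi$. It is $1$-homogeneous, subadditive and
weakly lower semicontinuous. If $w=W(\alpha,\beta)<\infty$, a \emph{midpoint} is
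a measure $\gamma$ with $2W^2(\alpha,\gamma)+2W^2(\gamma,\beta)\le w^2$. Both
distances then equal $w/2$.

\begin{lemma}[Midpoints up to a small mass]\label{lem:mid}
Let $\alpha,\beta\le M\m$, $w=W(\alpha,\beta)<\infty$ and $\delta>0$. There are
measures $\alpha'\le\alpha$, $\beta'\le\beta$ and $\gamma'\le\e^\delta M\m$, of
equal mass, such that
\[
W(\alpha',\gamma')\le\frac w2,\qquad W(\gamma',\beta')\le\frac w2,\qquad
(\alpha-\alpha')(X)\le\frac{|K|w^2}{8\delta}.
\]
\end{lemma}
\begin{proof}
Suppose that a midpoint is split as $\gamma=\gamma'+\gamma''$. Weight the optimal
plans from $\gamma$ to $\alpha$ and to $\beta$ by
$\mathrm d\gamma'/\mathrm d\gamma$. This gives splittings
$\alpha=\alpha'+\alpha''$ and $\beta=\beta'+\beta''$ with
$W(\alpha',\gamma')\le w/2$, $W(\gamma',\beta')\le w/2$ and
\begin{equation}\label{eq:split}
2W^2(\alpha',\gamma')+2W^2(\gamma',\beta')+W^2(\alpha'',\beta'')\le w^2.
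\end{equation}
Conversely, if \eqref{eq:split} holds, then $\gamma'$ plus any midpoint of
$\alpha'',\beta''$ is a midpoint of $\alpha,\beta$. A midpoint of
$\alpha'',\beta''$ exists by $\CD(K,\infty)$.

Let $M'=\e^\delta M$. Let $\mathcal C\subset L^2$ be the set of $b$ such that
$0\le b\le M'$ and $b\m\le\gamma$ for some midpoint $\gamma$ of $\alpha,\beta$.
This set is nonempty and convex. It is closed, because the splittings of
$\alpha$ and $\beta$ are weakly compact in $L^2$ and \eqref{eq:split} passes to
the limit. Let $b$ be the orthogonal projection of the constant $M'$ on
$\mathcal C$, so that
\begin{equation}\label{eq:projection}
\int(M'-b)(\tilde b-b)\dd\m\le0\qquad\forall\tilde b\in\mathcal C.
\end{equation}
Let $A=\{b=M'\}$, and split a midpoint $\gamma\ge b\m$ with
$\gamma'=b1_{X\setminus A}\m$. The common mass $a$ of
$\alpha'',\beta'',\gamma''$ is at least $M'\m(A)$. It remains to bound $a$ from
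above, and we may assume $a>0$.

Apply $\CD(K,\infty)$ to $\alpha''/a$ and $\beta''/a$, whose entropies are at
most $\log(M/a)$. It gives a midpoint $c\m$ of $\alpha'',\beta''$ with
\[
\int c\log(c/M)\dd\m\le|K|w^2/8.
\]
The function $\tilde b=(b1_{X\setminus A}+c)\wedge M'$ belongs to $\mathcal C$.
For this choice, the integrand in \eqref{eq:projection} vanishes on $A$ and
equals $(M'-b)\min\{c,M'-b\}$ outside $A$. So $c=0$ a.e.\ outside $A$. Jensen's
inequality now gives
\[
\int c\log(c/M)\dd\m\ge a\log\frac a{M\m(A)}\ge a\delta.\qedhere
\]
\end{proof}

\begin{lemma}[Chains]\label{lem:chain}
Let $\alpha,\beta\le M\m$, $w=W(\alpha,\beta)<\infty$, $R>0$ and $n\in\N$. There
are measures $\alpha_j,\beta_j\le\e^{4R}M\m$, $1\le j\le2^n$, with
$\alpha_j(X)=\beta_j(X)$ and
\[
W(\alpha_j,\beta_j)\le2^{-n}w,\qquad
\sum_{j=0}^{2^n}\|\alpha_{j+1}-\beta_j\|_1\le\frac{|K|w^2}R,
\]
where $\beta_0=\alpha$ and $\alpha_{2^n+1}=\beta$.
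\end{lemma}
\begin{proof}
Start from the single pair $(\alpha,\beta)$. At stage $k=0,\dots,n-1$, apply
Lemma~\ref{lem:mid} with $\delta_k=R2^{-k/2}$ to each of the $2^k$ pairs, and
replace that pair by $(\alpha',\gamma')$ and $(\gamma',\beta')$. The density
bound follows from $\sum_k\delta_k<4R$. At stage $k$ the sum of the mismatches
grows by at most
$2^{k+1}|K|4^{-k}w^2/(8\delta_k)=2^{-k/2}|K|w^2/(4R)$.
\end{proof}

\begin{proposition}[Sobolev functions and transport]\label{prop:sob}
For $f\in\V\cap L^\infty$ and $M,\eta>0$ there is $C$ such that
\begin{equation}\label{eq:sharp}
\Big|\int f\dd(\beta-\alpha)\Big|\le
\Big[\Big(\int\Gamma(f)\dd\alpha\Big)^{1/2}+\eta\Big]w+Cw^2
\end{equation}
whenever $\alpha,\beta\le M\m$ and $w=W(\alpha,\beta)<\infty$. The constant can
be chosen uniformly for $f$ in a compact subset of $\cA$.
\end{proposition}
\begin{proof}
First let $f\in\Lip_b$. Take a $\sigma$-compact set $S$ of full measure, and for
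$x\in S$ let
\[
g_r(x)=\sup\Big\{\frac{|f(x)-f(y)|}{\sfd(x,y)}:y\in S,\ 0<\sfd(x,y)\le r\Big\},
\qquad\sup\emptyset=0.
\]
Since $\sfd$ is lower semicontinuous, each set $\{g_r>c\}$ is the projection of
a $\sigma$-compact subset of $S\times S$. So $g_r$ is Borel. These functions are
uniformly bounded, and $\lim_{r\downarrow0}g_r\le\Lip_a(f)$. Splitting an
optimal plan according to whether $\sfd\le r$ gives
\begin{equation}\label{eq:elementary}
\Big|\int f\dd(\beta-\alpha)\Big|
\le\|g_r\|_{L^2(\alpha)}w+2r^{-2}\|f\|_\infty w^2.
\end{equation}
Apply this to the pairs of Lemma~\ref{lem:chain}, with $R=1$, and sum. As
$n\to\infty$ the quadratic terms coming from \eqref{eq:elementary} disappear,
and we get the bound $\e^2\sqrt M\|g_r\|_2w+|K|\|f\|_\infty w^2$. Letting
$r\downarrow0$ and using (H2), we find
\begin{equation}\label{eq:rough}
\Big|\int f\dd(\beta-\alpha)\Big|
\le\e^2\sqrt{M\cE(f)}\,w+|K|\|f\|_\infty w^2
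\qquad\forall f\in\V\cap L^\infty.
\end{equation}

Now let $f\in\V\cap L^\infty$ and take $f_n$ as in (H2), so that
$\cE(f-f_n)\to0$. Apply \eqref{eq:rough} to $f-f_n$ and \eqref{eq:elementary} to
$f_n$. Choosing first $n$ large and then $r$ small gives \eqref{eq:sharp}. These
choices do not depend on $\alpha$, since $\alpha\le M\m$. For a compact subset
of $\cA$, use a finite net and apply \eqref{eq:rough} to the differences.
\end{proof}

\subsection{First variation of the entropy}

\begin{lemma}\label{lem:var}
Let $\mu=\rho\m$ with $\rho\in\cR\cap\V$. Let $\sigma\in D(\ent)$ with
$w=W(\mu,\sigma)<\infty$. Suppose that $\varphi\in L^\infty$ satisfies
\begin{equation}\label{eq:subgrad}
\tfrac12W^2(\nu,\sigma)\ge\tfrac12w^2+\int\varphi\dd(\nu-\mu)
\qquad\forall\nu\in\cP^a.
\end{equation}
Then $\varphi\in\V$ and
$-\cE(\varphi,\rho)\le D:=\ent(\sigma)-\ent(\mu)-\frac K2w^2$.
\end{lemma}
\begin{proof}
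Take $\nu=\rho+\eps\xi$ in \eqref{eq:subgrad}. The triangle inequality and
\eqref{eq:upper} give $\int\varphi\xi\dd\m\le w\|\xi\|_\rho$ whenever
$\|\xi\|_\rho<\infty$. By \eqref{eq:dual}, $\varphi\in\V$ and
$\cE_\rho(\varphi)\le w^2$.

Let $\nu_s=r_s\m$, $s\in[0,1]$, be a geodesic from $\mu$ to $\sigma$ given by
$\CD(K,\infty)$, and put $H_s=\int(r_s\log(r_s/\rho)-r_s+\rho)\dd\m$. The
convexity inequality and \eqref{eq:subgrad} read
\[
H_s+\int\log\rho\dd(\nu_s-\mu)\le sD+O(s^2),\qquad
\int\varphi\dd(\nu_s-\mu)\le-sw^2+O(s^2).
\]
For $\lambda>0$ and $f=\log\rho+\lambda\varphi$, it follows that
\begin{equation}\label{eq:above}
H_s+\int f\dd(\nu_s-\mu)\le s(D-\lambda w^2)+O(s^2).
\end{equation}
The term $H_s$ pays for the part of $\nu_s$ with large density. Indeed, its
integrand is nonnegative, and with $M=\|\rho\|_\infty\exp(1+2\|f\|_\infty)$ we
have $H_s\ge2\|f\|_\infty\nu_s(\{r_s>M\})$. Restrict an optimal plan between
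$\mu$ and $\nu_s$ to $\{(x,y):r_s(y)\le M\}$. Its marginals satisfy
$\alpha\le\mu$, $\beta\le M\m$ and $W(\alpha,\beta)\le sw$. By
\eqref{eq:sharp}, for every $\eta>0$,
\[
H_s+\int f\dd(\nu_s-\mu)\ge\int f\dd(\beta-\alpha)
\ge-sw\big(\cE_\rho(f)^{1/2}+\eta\big)-O(s^2).
\]
Compare with \eqref{eq:above}, and let $s\downarrow0$ and then
$\eta\downarrow0$. Using $\cE_\rho(\varphi)\le w^2$, we get
\[
D\ge\lambda w^2-w\,\cE_\rho(f)^{1/2}
\ge\frac\lambda2w^2-\frac{\cE_\rho(f)}{2\lambda}
\ge-\cE_\rho(\varphi,\log\rho)-\frac{\cE_\rho(\log\rho)}{2\lambda}.
\]
Since $\cE_\rho(\varphi,\log\rho)=\cE(\varphi,\rho)$, the claim follows as
$\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rcd}]
\textbf{Step 1: equality of the distances.} By (H1) and
Remark~\ref{rem:bounded}, it suffices to prove $W_{\cE,*}(\mu,\nu)\le w$ when
$\mu,\nu\le M\m$ and $w=W(\mu,\nu)<\infty$. Let $\phi\in C^1([0,1];\cA)$ be a
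subsolution, fix $R,\eta>0$, and take the chain of Lemma~\ref{lem:chain} from
$\mu$ to $\nu$. Put $h=2^{-n}$ and $G_j^2=\int\Gamma(\phi_{jh})\dd\alpha_j$. By
Proposition~\ref{prop:sob}, uniformly in $j$,
\begin{align*}
\int\phi_{jh}\dd\beta_j-\int\phi_{(j-1)h}\dd\alpha_j
&\le hw(G_j+\eta)-\tfrac h2G_j^2+o(h)\\
&\le h\big(\tfrac12w^2+\eta w\big)+o(h).
\end{align*}
Summing over $j$ and letting $n\to\infty$ gives
\[
\int\phi_1\dd\nu-\int\phi_0\dd\mu
\le\tfrac12w^2+\eta w+\frac{|K|w^2}R\sup_s\|\phi_s\|_\infty.
\]
Now let $\eta\downarrow0$ and $R\to\infty$.

\textbf{Step 2: penalization of the target.} Fix $\mu=\rho\m$ and $\sigma$ in
$\cR$, at finite distance. For $L\in\N$ and $\nu\in\cP^a$ put
\[
J_L(\nu)=\inf_{\sigma'\in\cP^a}
\Big(\tfrac12W^2(\nu,\sigma')+L\|\sigma'-\sigma\|_1\Big).
\]
The function $J_L$ is finite and convex. It is also $L$-Lipschitz in $L^1$.
Indeed, given $\nu'\in\cP^a$ and a plan from $\nu$ to $\sigma'$, keep the part of
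the plan with first marginal $\nu\wedge\nu'$ and add the identity plan on
$(\nu'-\nu)^+$. The cost does not increase, and the second marginal changes by
at most $\|\nu-\nu'\|_1$. By infimal convolution, $J_L$ extends to a convex
Lipschitz function on $L^1$. So it has a subgradient in $L^\infty$ at every
point of $\cP^a$.

The infimum may be restricted to $\sigma'\le\sigma+\nu$. Indeed, replace the
part of the plan with second marginal $(\sigma'-\sigma)^+$ by the identity plan
on its first marginal. This increases neither the cost nor
$\|\sigma'-\sigma\|_1$. By weak compactness the restricted infimum is attained.

\textbf{Step 3: differentiation along the heat flow.} Let $\mu_t=\sfP_t\mu$, and
let $\sigma_{L,t}\le\sigma+\mu_t$ be a minimizer for $J_L(\mu_t)$. A subgradient
$\varphi$ of $J_L$ at $\mu_t$ satisfies \eqref{eq:subgrad} for the pair
$\mu_t,\sigma_{L,t}$. The function $t\mapsto J_L(\mu_t)$ is continuous on
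$[0,\infty)$ and locally Lipschitz on $(0,\infty)$. At its points of
differentiability, the subgradient inequality and Lemma~\ref{lem:var} give
\begin{equation}\label{eq:JL}
\begin{aligned}
\frac{\mathrm d}{\mathrm dt}J_L(\mu_t)
&=\int\varphi\,\Delta\sfP_t\rho\dd\m=-\cE(\varphi,\sfP_t\rho)\\
&\le\ent(\sigma_{L,t})-\ent(\mu_t)-\tfrac K2W^2(\mu_t,\sigma_{L,t}).
\end{aligned}
\end{equation}
By \eqref{eq:heat}, $w_t=W(\mu_t,\sigma)$ is finite and continuous. Moreover
\[
\tfrac12W^2(\mu_t,\sigma_{L,t})+L\|\sigma_{L,t}-\sigma\|_1
=J_L(\mu_t)\le\tfrac12w_t^2.
\]
So $\sigma_{L,t}\to\sigma$ in $L^1$ as $L\to\infty$, with uniformly bounded
densities, and $\ent(\sigma_{L,t})\to\ent(\sigma)$. By lower semicontinuity,
$W(\mu_t,\sigma_{L,t})\to w_t$ and $J_L(\mu_t)\to w_t^2/2$. The right side of
\eqref{eq:JL} is bounded on bounded time intervals, uniformly in $L$. Fatou's
lemma yields
\[
\tfrac12w_t^2-\tfrac12w_s^2\le
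\int_s^t\Big(\ent(\sigma)-\ent(\mu_r)-\tfrac K2w_r^2\Big)\dd r,
\qquad0\le s<t.
\]
The integrand is continuous, so \eqref{eq:EVI} follows.
\end{proof}

\section{Equivalence of the differentiable and metric conditions}\label{sec:main}

Let $K\in\R$ and $N\in[1,\infty]$.

\begin{theorem}[Energy measure spaces]\label{thm:main1}
For an energy measure space the following are equivalent:
\begin{itemize}
\item[(i)] $\BE(K,N)$ holds;
\item[(ii)] $\EVI(K,N)$ holds for $W_{\cE,*}$;
\item[(iii)] $\EVI(K,N)$ holds for $W_\cE$;
\item[(iv)] $\cE$ is isomorphic to the Cheeger energy of an extended $\RCD(K,N)$
space.
\end{itemize}
In this case $W_\cE=W_{\cE,*}$ on $\cP^a$, formula \eqref{eq:proj} holds, and
the space in {\rm(iv)} can be chosen $\tau$-compact and geodesic.
\end{theorem}

When the distance is given in advance, we need the following measurable form of
the Sobolev-to-Lipschitz property:
\begin{itemize}
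\item[(SL)] if $f\in\cA$, $\Gamma(f)\le1$, and $\pi\in\cP(X\times X)$ has both
marginals in $\cP^a$, then $|f(x)-f(y)|\le\sfd(x,y)$ for $\pi$-a.e.\ $(x,y)$.
\end{itemize}
It holds, for instance, if every such $f$ has a $1$-Lipschitz representative.

\begin{theorem}[Extended metric measure spaces]\label{thm:main2}
For a Hilbertian extended metric measure space, with $\cE=\Ch$, the following are
equivalent:
\begin{itemize}
\item[(a)] it is an extended $\RCD(K,N)$ space;
\item[(b)] $(D(\ent),W_\sfd)$ is geodesic and $\EVI(K,N)$ holds for $W_\sfd$;
\item[(c)] $\BE(K,N)$ and {\rm(SL)} hold.
\end{itemize}
In this case $W_\sfd=W_{\cE,*}=W_\cE$ on $\cP^a$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
(a)$\Rightarrow$(b). Theorems~\ref{thm:rcd} and~\ref{thm:conv} give
$W_\sfd=W_{\cE,*}$ and $\BE(K,\infty)$. So $\EVI(K,\infty)$ holds for $W_\sfd$
by Theorem~\ref{thm:known}(b), and Lemma~\ref{lem:upgrade} applies.

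(b)$\Rightarrow$(c). Theorem~\ref{thm:conv} gives $\BE(K,N)$. Next we check
$\CD(K,\infty)$, following the idea of \cite{DS}. Let $(\nu_s)$ be a unit speed
geodesic in $D(\ent)$ and $E(s)=\ent(\nu_s)$. Add the inequalities
\eqref{eq:EVI} at $t=0$ for $\mu=\nu_p$ and $\sigma=\nu_{p\pm h}$. For small $h$
we have $\Theta'(h)>0$, so the triangle inequality and $\Psi(a)\le a$ give
\[
E(p+h)+E(p-h)-2E(p)\ge2K\Theta(h)=Kh^2+O(h^4).
\]
Using this on finer and finer dyadic grids gives the $K$-convexity inequality at
dyadic points. Lower semicontinuity of $E$ gives it everywhere. Hence
$W_\sfd=W_{\cE,*}=W_\cE$, by Theorems~\ref{thm:rcd} and~\ref{thm:model}.

Suppose that (SL) fails for $f$ and $\pi$. After possibly changing the sign of
$f$, there is $a>0$ such that $\{f(y)-f(x)>a>\sfd(x,y)\}$ has positive
$\pi$-measure. The normalized restriction of $\pi$ to this set has marginals
$\mu,\nu\in\cP^a$ with
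$W_\sfd(\mu,\nu)\le a<\int f\dd(\nu-\mu)\le W_\cE(\mu,\nu)$, a contradiction.

(c)$\Rightarrow$(a). By (SL),
$W_{\max}(F_\sharp\mu,F_\sharp\nu)\le W_\sfd(\mu,\nu)$ for all $F\in\mathcal F$
and $\mu,\nu\in\cP^a$. By \eqref{eq:proj} and (H1), the three distances
coincide. Theorem~\ref{thm:dim} then gives $\CD(K,N)$ for $W_\sfd$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Theorems~\ref{thm:model} and~\ref{thm:dim}, (i) implies (ii), (iii), (iv) and
the final assertions. Each of (ii) and (iii) implies (i) by
Theorem~\ref{thm:conv}, and (iv) implies (i) by Theorem~\ref{thm:main2}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Abstract Wiener spaces}

Let $\cE$ be the Ornstein-Uhlenbeck form and $\sfd$ the Cameron-Martin distance.
Then $\BE(1,\infty)$ holds and $W_\sfd\le W_{\cE,*}$
\cite[Sect.~13.2, Prop.~12.2]{AES}. Every $f\in\cA$ with $\Gamma(f)\le1$ has a
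$1$-Lipschitz representative \cite{ES}. So \eqref{eq:proj} gives
$W_\cE\le W_\sfd$, and $W_\sfd=W_{\cE,*}=W_\cE$ on $\cP^a$.

\subsection{Contractivity without the Bakry-\'Emery condition}

Sturm \cite{Stu} showed that different forms can have the same intrinsic
distance. In infinite dimension this can happen while the heat flow remains
contractive.

\begin{theorem}[Contractivity is strictly weaker]\label{thm:ex}
There is an energy measure space, with $L^2$ separable and $\cA$ dense in $\V$,
such that:
\begin{itemize}
\item[(a)] $W:=W_\cE=W_{\cE,*}$, and $\CD(0,\infty)$ holds for $W$;
\item[(b)] $W(\sfP_t\mu,\sfP_t\nu)\le W(\mu,\nu)$ for all $\mu,\nu\in\cP^a$ and
$t\ge0$;
\item[(c)] $\BE(K,\infty)$ fails for every $K\in\R$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $X=(\R/\mathbb Z)\times\R^\N$, with coordinates $x,y_1,y_2,\dots$. Let $\m$
be the product of Lebesgue measure and standard Gaussian measures. Put
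\[
\nabla f=(\partial_xf,4\partial_1f,4^2\partial_2f,\dots),\qquad
\Gamma^0(f)=|\nabla f|_{\ell^2}^2.
\]
Let $\cE^0$ be the corresponding product Dirichlet form \cite[Ch.~V]{BH}. Its
domain $\V$ consists of the $f\in L^2$ with weak partial derivatives and
$\Gamma^0(f)\in L^1$. Smooth cylinder functions with bounded derivatives are
dense in $\V$.

Choose a smooth $\Phi:\R\to[\frac12,1]$ with $|\Phi'|\le1$, equal to $\frac12$
on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The series
$\ell(y)=\sum_n2^{-n}y_n$ converges a.e. Define $\cE$ on $\V$ by
\[
\Gamma(f)=\Phi(\ell)^2(\partial_xf)^2+\sum_{n\ge1}16^n(\partial_nf)^2.
\]
Since $\frac14\Gamma^0\le\Gamma\le\Gamma^0$, this is an energy measure space,
with the same algebra $\cA$ as $\cE^0$.

\textbf{Step 1: a gradient estimate for $\Gamma^0$.} We claim that the semigroup
$\sfP$ of $\cE$ satisfies
\begin{equation}\label{eq:wrong}
\Gamma^0(\sfP_tf)\le\sfP_t\Gamma^0(f)\qquad\forall f\in\V.
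\end{equation}
First replace $\ell$ by its partial sum $\ell_j$, and let $\sfP^j$ be the
resulting semigroup. On smooth cylinder functions,
$\sfP^j_tf(x,y)=\mathbb Ef(Z_t,Y_t)$. Here the $Y^n$ are independent
Ornstein-Uhlenbeck processes with generators
$16^n(\partial_n^2-y_n\partial_n)$, and
\[
Z_t=x+\sqrt2\int_0^t\Phi(\ell_j(Y_s))\dd B_s
\]
for an independent Brownian motion $B$. Only finitely many coordinates are
involved. Differentiate with respect to the initial point in a direction
$(a,h)$. Then $\delta Y^n_t=\e^{-16^nt}h_n$. Since $|\Phi'|\le1$ and
$|\ell_j(h)|\le|h|_{\ell^2}$, It\^o's isometry gives
\[
\mathbb E|\delta Z_t|^2\le a^2+2\int_0^t\sum_n|\delta Y^n_s|^2\dd s
=a^2+\sum_n16^{-n}\big(h_n^2-|\delta Y_t^n|^2\big).
\]
So the expectation of $|\delta Z_t|^2+\sum_n16^{-n}|\delta Y^n_t|^2$ is at most
its initial value. This quadratic form is dual to $\Gamma^0$, so the
Cauchy-Schwarz inequality gives \eqref{eq:wrong} for $\sfP^j$ and smooth
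cylinder functions.

If $u_j$ and $u$ are the $1$-resolvents of a given function for the two forms,
then $\|u_j-u\|_\V\le C\|(\Phi(\ell_j)^2-\Phi(\ell)^2)\partial_xu\|_2\to0$.
Hence $\sfP_t^j\to\sfP_t$ strongly in $L^2$. Lower semicontinuity and density
now give \eqref{eq:wrong}.

By \eqref{eq:wrong} and symmetry, $\sfP_t$ maps $\cE^0$-admissible curves to
$\cE^0$-admissible curves with the same speed. Thus $\sfP_t$ contracts
$W_{\cE^0}$. The same computation with $\Phi\equiv1$ shows that $\cE^0$
satisfies $\BE(0,\infty)$.

\textbf{Step 2: the two forms have the same distances.} By
Theorem~\ref{thm:model} and $\Gamma\le\Gamma^0$,
\[
W_{\cE^0}=W_{\cE^0,*}\le W_{\cE,*}\le W_\cE.
\]
Conversely, let $(\mu_s)$ be $\cE^0$-admissible with speed $c$. For a step
function equal to $f_i\in\cA$ on $(s_i,s_{i+1})$, the sum
$\sum_i\int f_i\dd(\mu_{s_{i+1}}-\mu_{s_i})$ is bounded by
$\|c\|_{L^2}\|\nabla f\|_{L^2(\mathrm d\mu_s\mathrm ds)}$. Riesz's theorem gives
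$v\in L^2(\mathrm d\mu_s\mathrm ds;\ell^2)$ with $\|v\|\le\|c\|_{L^2}$ and
\[
\int f\dd(\mu_t-\mu_s)=\int_s^t\!\!\int\langle\nabla f,v_r\rangle\dd\mu_r\dd r
\qquad\forall f\in\cA.
\]
Let $T_n$ be the translation by $3^n$ in the coordinate $y_n$. It preserves
$\cP^a$ and $\cA$, commutes with $\nabla$, and increases $\ell$ by $(3/2)^n$.
Since $|\nabla f|\le\sqrt{\Gamma(f)}/\Phi(\ell)$, the curve
$(T_n)_\sharp\mu_s$ is $\cE$-admissible, and
\[
W_\cE^2\big((T_n)_\sharp\mu_0,(T_n)_\sharp\mu_1\big)
\le\int_0^1\!\!\int\frac{|v_s|^2}{\Phi(\ell+(3/2)^n)^2}\dd\mu_s\dd s
\longrightarrow\|v\|^2
\]
by dominated convergence. Translating at constant speed, and using
$|\partial_nf|\le4^{-n}\sqrt{\Gamma(f)}$, we also have
$W_\cE(\mu_i,(T_n)_\sharp\mu_i)\le(3/4)^n$. Hence $W_\cE\le W_{\cE^0}$, and all
four distances coincide. Now (b) follows from Step 1, and (a) from
Theorem~\ref{thm:known}(c) applied to $\cE^0$.

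\textbf{Step 3: failure of $\BE$.} Suppose that $\cE$ satisfies $\BE(K,\infty)$.
By Theorem~\ref{thm:known}(b), Lemma~\ref{lem:lower} applies to $\cE$ and $W$.
Take $\rho=1$ and $\rho_\eps=1+\eps\xi$, and bound $L$ by \eqref{eq:upper} for
the form $\cE^0$, as we may since $W=W_{\cE^0}$. Then \eqref{eq:dual} for
$\cE^0$ gives $\cE^0(f)\le\cE(f)$ for all $f\in\V\cap L^\infty$. This is false
for $f=\sin2\pi x$.
\end{proof}

\begin{remark}
The proof of the first half of \cite[Thm.~10.14]{AES} uses the metric derivative
of a curve with respect to $W_\cE$ as an admissible speed. Under $\BE(K,\infty)$
this is justified by \cite[Lem.~10.9]{AES}, but it is not valid in general. In
the example, the metric derivative is determined by $\Gamma^0$, while
admissibility is determined by $\Gamma$. The second half of that theorem, that
$\BE(K,\infty)$ implies contractivity, is unaffected.
\end{remark}

\begin{thebibliography}{99}

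\bibitem{AES} L.~Ambrosio, M.~Erbar, G.~Savar\'e, \emph{Optimal transport,
Cheeger energies and contractivity of dynamic transport distances in extended
spaces}, Nonlinear Anal. 137 (2016). Statements and numbering refer to
arXiv:1506.05932 (June 2015).

\bibitem{AGMR} L.~Ambrosio, N.~Gigli, A.~Mondino, T.~Rajala, \emph{Riemannian
Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite
measure}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{AGS08} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Gradient flows in
metric spaces and in the space of probability measures}, 2nd ed.,
Birkh\"auser, 2008.

\bibitem{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces
with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{AGS15} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Bakry-\'Emery
curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann.
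Probab. 43 (2015).

\bibitem{BGGK} F.~Bolley, I.~Gentil, A.~Guillin, K.~Kuwada, \emph{Equivalence
between dimensional contractions in Wasserstein distance and the
curvature-dimension condition}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 18 (2018).

\bibitem{BH} N.~Bouleau, F.~Hirsch, \emph{Dirichlet forms and analysis on Wiener
space}, de Gruyter, 1991.

\bibitem{DS} S.~Daneri, G.~Savar\'e, \emph{Eulerian calculus for the
displacement convexity in the Wasserstein distance}, SIAM J. Math. Anal. 40
(2008).

\bibitem{DSS} L.~Dello Schiavo, K.~Suzuki, \emph{Configuration spaces over
singular spaces II. Curvature}, arXiv:2205.01379.

\bibitem{ES} O.~Enchev, D.~W.~Stroock, \emph{Rademacher's theorem for Wiener
functionals}, Ann. Probab. 21 (1993).

\bibitem{EH} M.~Erbar, M.~Huesmann, \emph{Curvature bounds for configuration
spaces}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{EKS} M.~Erbar, K.~Kuwada, K.-T.~Sturm, \emph{On the equivalence of the
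entropic curvature-dimension condition and Bochner's inequality on metric
measure spaces}, Invent. Math. 201 (2015).

\bibitem{Fu} M.~Fukushima, \emph{Regular representations of Dirichlet spaces},
Trans. Amer. Math. Soc. 155 (1971).

\bibitem{Ku} K.~Kuwada, \emph{Space-time Wasserstein controls and Bakry-Ledoux
type gradient estimates}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{Ra} T.~Rajala, \emph{Interpolated measures with bounded density in
metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct.
Anal. 263 (2012).

\bibitem{Sa} G.~Savar\'e, \emph{Sobolev spaces in extended metric-measure
spaces}, in Lecture Notes in Math. 2296, Springer, 2022.

\bibitem{Sto} P.~Stollmann, \emph{A dual characterization of length spaces with
application to Dirichlet metric spaces}, Studia Math. 198 (2010).

\bibitem{Stu} K.-T.~Sturm, \emph{Is a diffusion process determined by its
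intrinsic metric?}, Chaos Solitons Fractals 8 (1997).

\bibitem{Su} K.~Suzuki, \emph{Infinite interacting Brownian motions and EVI
gradient flows}, arXiv:2509.06869.

\bibitem{SY} K.~Suzuki, T.~Yokota, \emph{Stability of synthetic Ricci curvature
lower bounds for inverse limit extended metric measure spaces},
arXiv:2606.14322.

\bibitem{Wa} F.-Y.~Wang, \emph{Harnack inequalities on manifolds with boundary
and applications}, J. Math. Pures Appl. 94 (2010).

\end{thebibliography}
\end{document}
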